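\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\EDM}{\mathbb{D}_n}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}

\title{Euclidean Distance Matrix Completion without Incoherence:\\ Thresholds, Reconstruction, and Robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Euclidean distance matrix completion (EDMC) asks for $n$ points in $\R^r$ given a random subset of their pairwise distances. Recovery guarantees for efficient algorithms typically assume that the points are incoherent. We remove this assumption and show that convex programming reaches the information-theoretic threshold. Reveal the distances one at a time in random order. For fixed $r$, with high probability, at the first moment when every point has $r+1$ revealed distances, a semidefinite program recovers \emph{every} configuration in general position. One step earlier, no such configuration is determined by the data. For integer coordinates, recovery is exact and takes polynomial time. In arbitrary dimension, $O(n(\log n+r\log r))$ random distances suffice simultaneously for all configurations in general position, and this order is optimal for the program. For an arbitrary configuration, two affine invariants determine both the algorithmic and the information-theoretic threshold up to a factor $O(\log(r+1))$. The main tool is a restricted isometry inequality that holds for all hollow matrices with few negative eigenvalues, once a few rows and columns are deleted. It also yields robustness to adversarial measurement noise.
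\end{abstract}

\section{Introduction}

Sensor localization and molecular conformation both require reconstructing points from a small fraction of their distances. Let $P=(x_1,\dots,x_n)$ be a configuration in $\R^r$, with squared distance matrix $D_{ij}=\|x_i-x_j\|^2$. We observe $D_{ij}$ for the pairs in a set $\Omega$ and wish to compute all of $D$. Classical multidimensional scaling then returns $P$ up to a rigid motion. This is the Euclidean distance matrix completion (EDMC) problem. Finding a realization in $\R^r$ is NP-hard for worst-case $\Omega$ \cite{Saxe}. The basic question for random $\Omega$ is how many distances an efficient algorithm needs.

The standard approach treats EDMC as low-rank matrix completion, and its guarantees involve an incoherence parameter $\nu$, whose definition varies between papers. Tasissa and Lai \cite{TL} proved that trace minimization succeeds with $O(\nu rn\log^2n)$ distances. Non-convex methods are analyzed in \cite{GTK,LS,SCT}. Our starting point is the work of Smith, Cai and Tasissa \cite{SCT}. They prove local convergence of Riemannian gradient descent with $O(\nu^2r^2n\log n)$ distances. Their initialization also requires order $\kappa\nu r^{3/2}n^{7/4}\log^{3/4}n$ distances, where $\kappa$ is the condition number. They further show that $\nu$ measures the Mahalanobis diameter of the configuration. Thus a single distant point makes $\nu$ of order $n/r$, and the bounds become vacuous.

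Rigidity theory suggests that far less is needed. Lew, Nevo, Peled and Raz \cite{LNPR} proved that a generic configuration is determined as soon as the random graph of observed pairs has minimum degree $r+1$. For fixed $r$, this happens after $(\frac12+o(1))n\log n$ observations. Their theorem assumes algebraically independent coordinates and provides no algorithm.

We prove that the same threshold is attained in polynomial time, for all configurations in general position at once. We also determine the threshold for configurations that are not in general position.

\subsection{Contributions}
\begin{enumerate}
\item \textbf{Recovery at the exact threshold.} At the hitting time of minimum degree $r+1$, the basic semidefinite program recovers every configuration in general position (Theorem~\ref{thm:uniform}(a)). The configuration may be chosen after the sample and may be arbitrarily coherent or ill-conditioned.
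\item \textbf{All dimensions.} The program recovers all such configurations from $O(n(\log n+r\log r))$ distances. Both terms are necessary for this uniform guarantee (Theorem~\ref{thm:uniform}(b),(c)).
\item \textbf{A replacement for incoherence.} Let $h$ be the least number of points outside a hyperplane. In fixed dimension, every configuration with $h\ge2$ has threshold sampling probability $\Theta(\log h/h)$, both for the program and for identifiability. In growing dimension our upper and lower bounds differ by $O(\log(r+1))$ (Theorem~\ref{thm:instance}).
\item \textbf{Restricted isometry and robustness.} We prove a lower restricted isometry inequality with no incoherence assumption (Theorem~\ref{thm:rip}). It gives stable recovery of all but a small fraction of any configuration under arbitrary measurement noise (Theorem~\ref{thm:noise}).
\end{enumerate}

\subsection{Notation}
Throughout, $1\le r\le n-2$ and $P$ affinely spans $\R^r$. We set
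\[
k=r+1,\qquad v_i=(1,x_i)\in\R^k,\qquad V(A)=\operatorname{span}\{v_i:i\in A\}.
\]
The configuration is in \emph{general position} if every $k$ of the $v_i$ are linearly independent.

Let $\I$ be the set of unordered pairs of distinct elements of $[n]$. We view $\Omega\subseteq\I$ as a graph with neighborhoods $N(i)$. A \emph{$p$-random subset} contains each element independently with probability $p$, and $\Omega\sim G(n,p)$ means that $\Omega$ is a $p$-random subset of $\I$. A matrix is \emph{hollow} if its diagonal is zero. For symmetric $Z$ and $E\subseteq\I$, put $\|Z\|_E^2=\sum_{\alpha\in E}Z_\alpha^2$. The largest absolute entry is $\|Z\|_\infty$, and the Frobenius norm is $\|Z\|_F$. Logarithms are natural. ``With high probability'' means with probability tending to $1$ as $n\to\infty$.

\subsection{Organization}
Section~\ref{sec:prelim} records two elementary facts. Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:geometry} introduces the invariants that replace incoherence. Sections~\ref{sec:theory} and~\ref{sec:noise} state the main theorems. Section~\ref{sec:related} discusses earlier work and the origins of our techniques, and Section~\ref{sec:conclusion} concludes. The appendices contain the full proofs.

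\section{Preliminary Material}\label{sec:prelim}

\subsection{Distance Matrices and Inertia}
Let $\EDM$ be the cone of squared distance matrices of $n$ points in a Euclidean space of any dimension. Its elements are the matrices $\hat D_{ij}=X_{ii}+X_{jj}-2X_{ij}$ with $X\succeq0$. Equivalently, they are the hollow symmetric matrices with $-J\hat DJ\succeq0$, where $J=I-\frac1n\one\one^\top$. Call $c\in\R^n$ a \emph{dependency} if $\sum_ic_iv_i=0$.

\begin{lem}\label{lem:inertia}
Let $\hat D\in\EDM$ be realized by points $\hat x_i$, and let $Z=D-\hat D$. For a dependency $c$, put $g=\sum_ic_i\hat x_i$. Then
\begin{equation}\label{eq:dependency}
c^\top Zc=2\|g\|^2,\qquad (Zc)_l-(Zc)_i=2\langle g,\hat x_l-\hat x_i\rangle\quad\text{for all }i,l.
\end{equation}
In particular, $Z$ is hollow and has at most $k$ negative eigenvalues.
\end{lem}
\begin{proof}
Expanding the squares gives $(Zc)_l=\sum_ic_i(\|x_i\|^2-\|\hat x_i\|^2)+2\langle g,\hat x_l\rangle$. Both identities follow, since $\sum_lc_l=0$. The dependencies form a subspace of codimension $k$.
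\end{proof}

\subsection{Identifiability}
We say that $\Omega$ \emph{determines} $P$ if every configuration in $\R^r$ with the same distances on $\Omega$ has distance matrix $D$. This is necessary for recovery by any method.

\begin{lem}\label{lem:reflect}
Suppose every hyperplane misses at least two points of $P$. If $v_i\notin V(N(i))$ for some $i$, then $\Omega$ does not determine $P$.
\end{lem}
\begin{proof}
Some hyperplane contains the neighbors of $x_i$ but not $x_i$. Reflecting $x_i$ in it preserves the observed distances and changes the distance to any other point outside it.
\end{proof}

\section{The Semidefinite Approach to EDMC}\label{sec:alg}

We analyze the classical feasibility program \cite{AKW,SY}
\begin{equation}\label{eq:sdp}
\text{find }\hat D\in\EDM\quad\text{subject to}\quad \hat D_\alpha=D_\alpha\ \text{ for all }\alpha\in\Omega .
\end{equation}
It has no objective or tuning parameter and does not use $r$. Uniqueness of its solution is called \emph{universal rigidity}.

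Semidefinite programs are solved only approximately, so a polynomial running time requires an error bound as well. Let $\Lambda\ge2$ be the maximum of $1+\|a\|_1$ over all representations $v_i=\sum_{j\in A}a_jv_j$ in which $(v_j)_{j\in A}$ is linearly independent. For $\hat D\in\EDM$, put
\[
\Delta=\max\{1,\|\hat D\|_\infty\},\qquad M=10n^2\Lambda^3\sqrt\Delta .
\]

\begin{defn}\label{def:recover}
The set $\Omega$ \emph{recovers} $P$ if, for every $\hat D\in\EDM$ and every $0\le\gamma\le M^{-2}$,
\[
\max_{\alpha\in\Omega}|D_\alpha-\hat D_\alpha|\le\gamma^{n^3}
\quad\Longrightarrow\quad \|D-\hat D\|_\infty\le M^2\gamma .
\]
\end{defn}

Taking $\gamma=0$ shows that $D$ is then the only solution of \eqref{eq:sdp}. The quantity $M$ affects the working precision but never the number of samples.

\subsection{Implementation Efficiency}
Suppose the coordinates are integers of absolute value at most a given integer $R\ge1$.

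\begin{alg}\label{alg:main}
Set $M_0=(nR)^{5n}$ and $\eps=(3M_0^2)^{-n^3}$.
\begin{enumerate}
\item Find $X\succeq0$ with $\tr X\le2n^2R^2$ and $|X_{ii}+X_{jj}-2X_{ij}-D_{ij}|\le\eps$ for all $\{i,j\}\in\Omega$.
\item For every pair, output the integer nearest to $X_{ii}+X_{jj}-2X_{ij}$.
\end{enumerate}
\end{alg}

\begin{prop}
Algorithm~\ref{alg:main} can be implemented with a number of bit operations polynomial in $n$ and $\log R$. If $\Omega$ recovers $P$, its output is $D$.
\end{prop}
\begin{proof}
Let $X_*$ be the Gram matrix of $P$. The feasible set in Step~1 contains the Frobenius ball of radius $\eps/4$ about $X_*+(\eps/4)I$. It lies in a ball of radius $2n^2R^2$ and has a polynomial-time separation oracle. The ellipsoid method \cite{GLS} therefore finds a feasible point in polynomial time.

Cramer's rule gives $\Lambda\le1+k\cdot k!\,R^k\le(nR)^n$. Also $\Delta\le4n^2R^2$, so $M\le M_0$. Definition~\ref{def:recover} with $\gamma=1/(3M_0^2)$ shows that every entry is within $1/3$ of its true integer value.
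\end{proof}

\section{Geometric Interpretation of the Sampling Threshold}\label{sec:geometry}

Lemma~\ref{lem:reflect} points to concentration on affine subspaces as the obstruction to recovery. For a proper linear subspace $F\subset\R^k$, let $\out(F)=|\{i:v_i\notin F\}|$. Define
\[
h=\min_F\out(F),\qquad \sigma=\min_F\frac{\out(F)}{\codim F}.
\]
Thus $h$ is the least number of points outside a hyperplane, and lowering the affine dimension by $d$ requires deleting at least $d\sigma$ points. These are the cogirth and the strength of the affine matroid of $P$. They are invariant under invertible affine maps and satisfy $1\le\sigma\le h\le k\sigma$. In general position, $h=n-r$ and $\sigma=n/k$.

Let $u_1,\dots,u_n$ be the rows of an orthonormal basis for the column space of the centered $n\times r$ point matrix. The incoherence condition of \cite[Section~4]{SCT} is $\max_{i,j}\|u_i-u_j\|^2\le2\nu r/n$, where $\nu\ge1$.

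\begin{lem}\label{lem:nu}
Under this condition, $\sigma\ge n/(3\nu r)$.
\end{lem}
\begin{proof}
Since $\sum_ju_j=0$, we have $\|u_i\|^2\le2\nu r/n$. Consider the matrix with rows $v_i$. The projector onto its column space has diagonal entries $1/n+\|u_i\|^2\le3\nu r/n$. If $\codim F=d$, the vectors $(\langle f,v_i\rangle)_{i\le n}$ with $f\perp F$ form a $d$-dimensional subspace of that column space, supported on $\out(F)$ coordinates. Taking the trace of its projector gives $d\le3\nu r\out(F)/n$.
\end{proof}

There is no converse. Moving one point far away while keeping general position forces $\nu\ge n/(4r)$ and leaves $h$ and $\sigma$ unchanged.

\section{Theoretical Analysis}\label{sec:theory}

\subsection{Restricted Isometry after Trimming}
A hollow matrix supported on one row and column has at most one negative eigenvalue, and it can vanish on $\Omega$. An isometry inequality for such matrices must therefore allow exceptional rows. The next theorem bounds their number.

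\begin{thm}[Trimmed restricted isometry]\label{thm:rip}
There is an absolute constant $K\ge1$ with the following property. Let $\Omega\sim G(n,p)$, let $\rho\ge1$ be an integer, and let
\[
b\ge K\rho\log(e+np)/p .
\]
With probability at least $1-2e^{-b}$, the following holds for every $\eta\ge0$ and every hollow symmetric $Z$ with at most $\rho$ eigenvalues smaller than $-\eta$. There is $B\subseteq[n]$ with $|B|<b$ such that
\begin{equation}\label{eq:rip}
\sum_{j\notin B}Z_{ij}^2\le\frac{K}{pb}\|Z\|_\Omega^2+n^2\eta^2\qquad\text{for all }i\notin B .
\end{equation}
\end{thm}
\begin{proof}[Proof sketch]
Take $\eta=0$. Diagonal scaling preserves both the inertia and the zero pattern of $Z$, so we may scale down its heavy rows. The scaled matrix $W$ has trace zero, so its nuclear norm is at most $2\sqrt\rho\,\|W\|_F$. If many rows were scaled, a constant fraction of the mass of $W$ lies in a difference of two positive semidefinite matrices with small diagonals. A uniform sampling inequality shows that $\Omega$ detects this mass. See Appendices~\ref{app:sampling} and~\ref{app:rip}.
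\end{proof}

To check the hypothesis on $b$ we use an elementary fact: for each $K'$ there is $C'$ such that
\begin{equation}\label{eq:loglog}
a\ge2,\quad y\ge C'a\log a\quad\Longrightarrow\quad y\ge K'a\log(e+y).
\end{equation}

\subsection{Recovery in General Position}
Order $\I$ uniformly at random, and let $\Omega_m$ consist of the first $m$ pairs. Let $m_*$ be the first time at which $\Omega_m$ has minimum degree $k=r+1$.

\begin{thm}[Uniform recovery]\label{thm:uniform}
There are absolute constants $c,C>0$ such that the following hold, with $r$ allowed to depend on $n$.
\begin{enumerate}
\item[(a)] If $k\log k\le c\log n$, then with high probability $\Omega_{m_*}$ recovers every configuration in general position in $\R^r$. For $m<m_*$, the set $\Omega_m$ determines no such configuration.
\item[(b)] If $p\ge C(\log n+k\log k)/n$, then with probability at least $1-1/n$, the set $\Omega\sim G(n,p)$ recovers every configuration in general position in $\R^r$.
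\item[(c)] If $p\le\min\{\frac12,\,c(\log n+k\log k)/n\}$, then with high probability there is a configuration in general position for which \eqref{eq:sdp} has more than one solution.
\end{enumerate}
\end{thm}
\begin{proof}[Proof sketch]
By Lemma~\ref{lem:inertia} and Theorem~\ref{thm:rip}, any solution of \eqref{eq:sdp} is correct outside a set of at most $n/10$ points. At least half of the points in any such set have $k$ neighbors outside it, and trilateration shows that they are correct too. Repeating this empties the set. Part~(c) comes from a proper $k$-coloring of $\Omega$. See Appendices~\ref{app:propagation} and~\ref{app:uniform}.
\end{proof}

\subsection{Recovery of Arbitrary Configurations}

\begin{thm}[Threshold of a given configuration]\label{thm:instance}
There are absolute constants $c,C>0$ such that the following hold for every fixed configuration $P$ and $\Omega\sim G(n,p)$.
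\begin{enumerate}
\item[(a)] If $\displaystyle p\ge C\Big(\frac{\log k}{\sigma}+\frac{\log h}{h}\Big)$, then $\Omega$ recovers $P$ with probability at least $1-1/h$.
\item[(b)] If $h\ge2$ and $\displaystyle p\le c\Big(\frac1\sigma+\frac{\log h}{h}\Big)$, then $\Omega$ determines $P$ with probability at most $1/10$.
\end{enumerate}
\end{thm}
\begin{proof}[Proof sketch]
For (a), we first pass to at most $k^2h$ points that preserve $h$ and $\sigma$. Suppose a solution is correct outside a set $B$. After discarding a small part of $B$, its error is supported on $B\times B$ and has at most $|B|/\sigma$ negative eigenvalues. Theorem~\ref{thm:rip} then gives a smaller exceptional set, and we iterate. Part~(b) follows from Lemma~\ref{lem:reflect}. See Appendix~\ref{app:instance}.
\end{proof}

For fixed $r$, both bounds have order $\log h/h$, because $1/\sigma\le k/h$. For all $r$, Lemma~\ref{lem:nu} shows that (a) applies whenever $p\ge6C\nu r\log n/n$.

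\section{Robustness Guarantees}\label{sec:noise}

The noise model in \cite{SCT} perturbs the points, so the data remain exact distances of a configuration. Here we observe $D+\Xi$ on $\Omega$, where $\Xi$ is an arbitrary symmetric matrix that may depend on $\Omega$ and $P$. Call $\hat D\in\EDM$ \emph{admissible} if $\|\hat D-D-\Xi\|_\Omega\le\|\Xi\|_\Omega$. Every least-squares fit over $\EDM$ is admissible.

\begin{thm}[Robustness]\label{thm:noise}
There is an absolute constant $C$ such that the following holds. Let $0<\delta<1$, let $np\ge C(k/\delta)\log(k/\delta)$, and let $\Omega\sim G(n,p)$. With probability at least $1-2e^{-\delta n}$, for every $P$, every $\Xi$ and every admissible $\hat D$, there is a set $B$ with $|B|<\delta n$ and
\[
\frac1n\sum_{j\notin B}(\hat D_{ij}-D_{ij})^2\le\frac{4K}{\delta}\cdot\frac{\|\Xi\|_\Omega^2}{pn^2}
\qquad\text{for all }i\notin B .
\]
\end{thm}
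\begin{proof}
We have $\|D-\hat D\|_\Omega\le2\|\Xi\|_\Omega$. By Lemma~\ref{lem:inertia} and \eqref{eq:loglog}, Theorem~\ref{thm:rip} applies with $\rho=k$, $b=\delta n$ and $\eta=0$.
\end{proof}

The factor $4K/\delta$ does not depend on the dimension, diameter, incoherence or condition number. An exceptional set is unavoidable at this generality, since $\Omega$ need not determine $P$.

\section{Related Work}\label{sec:related}

\subsection{Euclidean Distance Matrix Completion and Rigidity}
The connection between \eqref{eq:sdp}, universal rigidity and trilateration is developed in \cite{SY,ZSY}. Connelly, Gortler and Theran \cite{CGT} raise the problem of characterizing the graphs on which the program succeeds for every generic configuration. Theorem~\ref{thm:uniform}(a) shows that a random graph acquires this property as soon as its minimum degree permits. For generic rigidity of random graphs, see \cite{LNPR} in fixed dimension and \cite{KLM} in growing dimension. Our final step, which extends a large correct set using expansion, follows \cite{LNPR}.

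For $r=1$, Gir\~ao et al.\ \cite{GIMPS} proved a hitting-time theorem for a fixed configuration. Montgomery, Nenadov, Portier and Szab\'o \cite{MNPS} made it uniform over all configurations of distinct points and asked for an efficient algorithm in that setting. Theorem~\ref{thm:uniform}(a) extends their theorem to higher dimensions and provides an algorithm in the bit model. Barnes et al.\ \cite{BPPRS} showed that $n-o(n)$ points of an arbitrary fixed configuration are determined when $p>n^{-2/(r+4)}$.

\subsection{Matrix Completion}
Coherent matrices can be completed when sampling is adapted to their leverage scores \cite{CBSW}. Under uniform sampling, Kelner et al.\ \cite{KLLST} complete most rows and columns of an arbitrary low-rank matrix, and they complete all of it under a regularity assumption on its subspaces. Yan et al.\ \cite{Yan} recently obtained the optimal incoherence-based rate for nuclear norm minimization. They also prove minimum-rank identifiability in terms of a support parameter analogous to $\sigma$, and they record the trace argument used in Lemma~\ref{lem:nu}. Their convex guarantee still assumes incoherence.

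\subsection{Scaling and Sampling Inequalities}
Balancing by rescaling is familiar from Forster's work \cite{Forster}, and Kwan and Wigderson \cite{KW} used matrix scaling to bound inertia. The closest argument to Theorem~\ref{thm:rip} that we know is due to Chen and Zhang \cite{CZ}. They combine scaling with an energy bound for matrices of bounded factorization norm to show that weighted adjacency matrices of $G(n,1/2)$ have $\Omega(n/\log n)$ nonnegative eigenvalues. Our application must allow arbitrarily many zero eigenvalues, sparse samples and nonzero sampled entries, and it must locate the exceptional rows.

Proposition~\ref{prop:sampling} is related to the max-norm bounds of Foygel and Srebro \cite{FS}. Its proof charges corrections at all scales to one potential, as Burstein, Iosevich and Krause \cite{BIK} do for Fourier sampling. The potential is the log-determinant regularizer used by Christiano \cite{Christiano}. The layering and sampling in Appendix~\ref{app:instance} adapt ideas of Nagamochi and Ibaraki \cite{NI} and Karger \cite{Karger}.

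\section{Conclusion and Future Work}\label{sec:conclusion}
In fixed dimension and general position, efficient recovery from random distances becomes possible at exactly the same moment as identifiability. For other configurations in fixed dimension, the two thresholds agree up to a constant factor.

Two questions remain. Algorithm~\ref{alg:main} runs in polynomial time but is far more expensive than the method of \cite{SCT}, and we do not prove that a first-order method reaches these thresholds. In growing dimension, we also do not know whether $O(n(r+\log n))$ distances suffice for each fixed configuration in general position. Theorem~\ref{thm:uniform}(c) excludes only a uniform guarantee of that order for \eqref{eq:sdp}.

\appendix

\section{A Uniform Sampling Inequality}\label{app:sampling}

Let $\K=\{X\succeq0: X_{ii}\le1\text{ for all }i\}$. Put $t_\ell=2^{-\ell}$ for $\ell\ge1$, and put $L=\log(e+np)$.

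\begin{lem}[Encoding at all scales]\label{lem:encode}
For every $E\subseteq\I$ there is a map $\Psi:\R^E\to\K$ such that each $X\in\K$ admits $z_1,z_2,\ldots\in\mathbb Z^E$ with
\[
|X_\alpha-\Psi(t_\ell z_\ell)_\alpha|\le t_\ell\quad(\alpha\in E,\ \ell\ge1),
\qquad \sum_{\ell\ge1}t_\ell^2\|z_\ell\|_1\le16\tr X .
\]
\end{lem}
\begin{proof}
For $W\in\K$, let $\Phi(W)=4(\tr W-\log\det(I+W))$, so that $0\le\Phi(W)\le4\tr W$. Write $S=I+W$. The second derivative of $\Phi$ in a symmetric direction $H$ is $4\|S^{-1/2}HS^{-1/2}\|_F^2$. This is at least $\|H\|_\infty^2$, because
\[
|H_{ij}|\le\sqrt{S_{ii}S_{jj}}\,\|S^{-1/2}HS^{-1/2}\|_F\le2\|S^{-1/2}HS^{-1/2}\|_F .
\]
Let $\Psi(y)$ be the minimizer over $\K$ of $f_y(W)=\Phi(W)-\sum_{\alpha\in E}y_\alpha W_\alpha$. Strong convexity gives
\[
f_y(W)\ge f_y(\Psi(y))+\tfrac12\|W-\Psi(y)\|_\infty^2\qquad(W\in\K).
\]

Fix $X$, and define $g(y)=f_y(X)-f_y(\Psi(y))\ge0$. Then $g(0)\le4\tr X$. Suppose that $s(X_\alpha-\Psi(y)_\alpha)>t>0$ for some sign $s$ and some $\alpha\in E$. Let $y'=y+st\,e_\alpha$. For $W\in\K$ and $\xi=W_\alpha-\Psi(y)_\alpha$,
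\begin{align*}
f_{y'}(X)-f_{y'}(W)&=f_y(X)-f_y(W)-st(X_\alpha-W_\alpha)\\
&\le g(y)-\tfrac12\xi^2-t^2+st\xi\ \le\ g(y)-\tfrac12t^2 .
\end{align*}
Thus $g(y')\le g(y)-t^2/2$.

Start from $y=0$. For $\ell=1,2,\dots$, perform such updates with $t=t_\ell$ until none is possible. If stage $\ell$ uses $m_\ell$ updates, then $\sum_\ell m_\ell t_\ell^2\le8\tr X$. In particular, every stage ends. At the end of stage $\ell$, the required approximation holds and $y=t_\ell z_\ell$, where $z_\ell$ is integral and $\|z_\ell\|_1\le\sum_{a\le\ell}2^{\ell-a}m_a$. Hence
\[
\sum_\ell t_\ell^2\|z_\ell\|_1\le\sum_am_at_a^2\sum_{\ell\ge a}2^{a-\ell}\le16\tr X. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:sampling}
Let $\Omega\sim G(n,p)$, $b\ge1/p$ and $K_0=2\cdot10^4$. With probability at least $1-2e^{-b}$, all $X,Y\in\K$ satisfy
\begin{equation}\label{eq:sampling}
p\|X-Y\|_\I^2\le K_0\Big(\|X-Y\|_\Omega^2+(\tr X+\tr Y+b)L\Big).
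\end{equation}
\end{prop}
\begin{proof}
Let $\Omega'$ be an independent copy of $\Omega$, and let $E=\Omega\cup\Omega'$. Given $E$, its elements belong to $\Omega$ independently with probability $1/(2-p)\ge1/2$. For a set $T\subseteq E$ determined by $E$,
\[
\mathbb E\big[e^{-|T\cap\Omega|}\,\big|\,E\big]\le\Big(\frac{1+e^{-1}}2\Big)^{|T|}\le e^{-|T|/3}.
\]
So $|T|>3(|T\cap\Omega|+w)$ has conditional probability at most $e^{-w}$.

\emph{Step 1: a union bound.} Take the map $\Psi$ of Lemma~\ref{lem:encode}, which depends only on $E$. For $\ell\ge1$ and $z,z'\in\mathbb Z^E$, define
\[
T(\ell,z,z')=\{\alpha\in E:|\Psi(t_\ell z)_\alpha-\Psi(t_\ell z')_\alpha|>3t_\ell\}.
\]
Let $\mathcal G$ be the event that all these sets satisfy
\[
|T|\le3\big(|T\cap\Omega|+2L(\|z\|_1+\|z'\|_1)+7b+\ell\big).
\]
With $x=e^{-2L}\le\min\{e^{-2},(np)^{-2}\}$, summing over $\ell,z,z'$ gives
\[
\mathbb P(\mathcal G^c\mid E)\le e^{-7b}\Big(\frac{1+x}{1-x}\Big)^{2|E|}\le e^{-7b}(1+6x)^{|E|}.
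\]
The variable $|E|$ is binomial with mean at most $pn^2$. Therefore
\[
\mathbb P(\mathcal G^c)\le e^{-7b+6xpn^2}\le e^{-7b+6/p}\le e^{-b}.
\]

\emph{Step 2: summing over scales.} Assume $\mathcal G$. Let $z_\ell,z'_\ell$ encode $X,Y$, and put $H=X-Y$ and $T_\ell=T(\ell,z_\ell,z'_\ell)$. Then
\[
\{\alpha\in E:|H_\alpha|>5t_\ell\}\subseteq T_\ell\subseteq\{\alpha\in E:|H_\alpha|>t_\ell\}.
\]
Every entry of $H$ lies in $[-2,2]$. For $|a|\le2$,
\[
a^2\le100\sum_\ell t_\ell^2\,\one\{|a|>5t_\ell\},\qquad
\sum_\ell t_\ell^2\,\one\{|a|>t_\ell\}\le\tfrac43a^2 .
\]
Using these inequalities and Lemma~\ref{lem:encode}, we obtain
\begin{align}
\|H\|_E^2\le100\sum_\ell t_\ell^2|T_\ell|
&\le300\Big(\tfrac43\|H\|_\Omega^2+32L(\tr X+\tr Y)+\tfrac73b+\tfrac49\Big)\notag\\
&\le\tfrac12K_0\big(\|H\|_\Omega^2+(\tr X+\tr Y+b)L\big).\label{eq:double}
\end{align}

\emph{Step 3: removing the second sample.} For each $\Omega$ for which \eqref{eq:sampling} fails, fix a violating pair $X,Y$. Given $\Omega$, the variable $\|H\|_{\Omega'}^2$ has mean $\mu=p\|H\|_\I^2>K_0$ and variance at most $4\mu$. By Chebyshev's inequality, it is at least $\mu/2$ with probability at least $1/2$. In that case \eqref{eq:double} fails, so $\mathcal G$ fails. Hence \eqref{eq:sampling} fails with probability at most $2\,\mathbb P(\mathcal G^c)$.
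\end{proof}

\section{Restricted Isometry (Proof of Theorem~\ref{thm:rip})}\label{app:rip}

Let $K=400K_0$, and assume the event of Proposition~\ref{prop:sampling}. Fix $Z$ and $\eta$ as in the theorem, and fix $\tau$ strictly larger than the right side of \eqref{eq:rip}.

\emph{Scaling.} Maximize
\[
\sum_i\log s_i-\frac1\tau\sum_{i<j}s_is_jZ_{ij}^2\qquad\text{over }s\in(0,1]^n .
\]
A maximizer exists, because the objective tends to $-\infty$ when any $s_i\to0$. At a maximizer, $s_i\sum_js_jZ_{ij}^2\le\tau$ for all $i$, with equality on $B=\{i:s_i<1\}$. Put
\[
S=\diag(\sqrt{s_i}),\qquad W=\tau^{-1/2}SZS,\qquad u=\|W\|_F^2 .
\]
Every row of $W$ has norm at most $1$, and $|B|\le u$. Moreover, $\sum_{j\notin B}Z_{ij}^2\le\tau$ for $i\notin B$. It suffices to prove $u<b$. The theorem then follows by decreasing $\tau$, since there are only finitely many sets $B$.

\emph{Inertia.} Suppose $u\ge b$. By Sylvester's law, $W+\eta\tau^{-1/2}S^2$ has at most $\rho$ negative eigenvalues. Since $\eta\tau^{-1/2}S^2\preceq I/n$, at most $\rho$ eigenvalues of $W$ are smaller than $-1/n$. Write $W=W_+-W_-$ for its positive and negative parts. They have the same diagonal, because $W$ is hollow. By Cauchy--Schwarz,
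\[
\tr W_+=\tr W_-\le\sqrt{\rho u}+1\le2\sqrt{\rho u}.
\]

\emph{Trimming.} Let $\theta=8\sqrt{\rho/u}$ and $U=\{i:(W_+)_{ii}>\theta\}$, so that $|U|\le u/4$. Obtain $X$ and $Y$ from $W_+/\theta$ and $W_-/\theta$ by setting the rows and columns in $U$ to zero. Then $X,Y\in\K$ and $\tr X+\tr Y\le u/2$. The deleted rows and columns carry squared Frobenius mass at most $2|U|\le u/2$ in $W$. Hence
\[
\theta^2\|X-Y\|_\I^2\ge\frac u4,\qquad
\theta^2\|X-Y\|_\Omega^2\le\frac{\|Z\|_\Omega^2}{\tau}\le\frac{pb}{K}.
\]
Multiply \eqref{eq:sampling} by $\theta^2=64\rho/u$. Since $b\le u$ and $\rho L\le pb/K$,
\[
\frac{pu}4\le K_0\Big(\frac{pb}K+96\rho L\Big)\le\frac{97K_0}{K}\,pb<\frac{pb}4 .
\]
This contradicts $u\ge b$. \qed

\section{Propagation of Accuracy}\label{app:propagation}

Fix $\hat D\in\EDM$ and put $Z=D-\hat D$. A reader interested only in uniqueness may take $\eps=0$ below.

\begin{lem}\label{lem:propagate}
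Let $A,A'\subseteq[n]$ be disjoint and let $0\le\eps\le1$. Suppose $|Z_{ij}|\le\eps$ on $\Omega$ and on $A\times A$. Put $\eps'=4\Lambda\sqrt{\Delta\eps}$ and $\eta=2n\Lambda^2\eps'$.
\begin{enumerate}
\item[(a)] If $v_i\in V(N(i)\cap A)$ for every $i\in A'$, then $|Z_{ij}|\le M\sqrt\eps$ for all $i,j\in A\cup A'$.
\item[(b)] If $V(N(i)\cap A)=V(A)$ for every $i\in A'$, then $|Z_{ij}|\le\eps'$ on $A'\times A$. Moreover, the principal submatrix $Z_{A'A'}$ has at most $k-\dim V(A)$ eigenvalues smaller than $-\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $c$ be a dependency such that $\|c\|_1\le\Lambda$ and $|Z_{ij}|\le\eps$ for all $i,j$ in its support. In the notation of \eqref{eq:dependency}, $2\|g\|^2\le\Lambda^2\eps$. Also $|(Zc)_i|\le\Lambda\eps$ on the support. The second identity in \eqref{eq:dependency} now gives
\begin{equation}\label{eq:transfer}
\|Zc\|_\infty\le3\Lambda\sqrt{\Delta\eps}.
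\end{equation}

(a) For $i\in A'$, write $v_i=\sum_ja_jv_j$ over a linearly independent subset of $N(i)\cap A$. Applying \eqref{eq:transfer} to $c=e_i-a$ gives, for every $l$,
\[
|Z_{il}|\le3\Lambda\sqrt{\Delta\eps}+\Lambda\max_{j\in A}|Z_{jl}| .
\]
For $l\in A$, the right side is at most $\eps'$. It follows that for $l\in A'$ it is at most $2\Lambda\eps'\le M\sqrt\eps$.

(b) For $i\in A'$ and $l\in A$, write $v_l=\sum_ja_jv_j$ over a linearly independent subset of $N(i)\cap A$. The dependency $c=e_l-a$ is supported in $A$. Hence $|Z_{il}|\le|(Zc)_i|+\Lambda\eps\le\eps'$.

The vectors $y\in\R^{A'}$ with $\sum_iy_iv_i\in V(A)$ form a subspace of codimension at most $k-\dim V(A)$. Choose a basis of $V(A)$ among $(v_j)_{j\in A}$, and extend it by other $v_j$ to a basis of $\R^k$. For $y$ in this subspace, expanding each $v_i$ in that basis gives $\sum_iy_iv_i=\sum_{j\in A}a_jv_j$ with $\|a\|_1\le\Lambda\|y\|_1$. Since $y-a$ is a dependency,
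\[
0\le(y-a)^\top Z(y-a)\le y^\top Zy+(2\Lambda+\Lambda^2)\eps'\|y\|_1^2\le y^\top Zy+\eta\|y\|^2 .
\]
The eigenvalue bound follows from the min--max principle.
\end{proof}

To verify Definition~\ref{def:recover}, suppose that $|Z_\alpha|\le\eps_0:=\gamma^{n^3}$ on $\Omega$, where $0\le\gamma\le M^{-2}$. Define $\eps_{t+1}=M\sqrt{\eps_t}$. As long as $2^t\le n^3$, this sequence is nondecreasing and
\[
\eps_t\le M^2\eps_0^{\,2^{-t}}\le M^2\gamma\le1 .
\]
Call a set $A$ \emph{$t$-accurate} if $|Z_{ij}|\le\eps_t$ on $A\times A$. It suffices to show that
\begin{equation}\label{eq:goal}
[n]\text{ is $t$-accurate for some }t\le3\log_2n .
\end{equation}

\section{General Position (Proof of Theorem~\ref{thm:uniform})}\label{app:uniform}

Consider two properties of $\Omega$, neither of which involves $P$.
\begin{enumerate}
\item[(R)] Every hollow symmetric $Z$ with at most $k$ negative eigenvalues admits a set $B$ with $|B|\le n/10$ and $|Z_{ij}|\le\|Z\|_\Omega$ for all $i,j\notin B$.
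\item[(X)] In every set $B$ with $|B|\le n/10$, at least half of the vertices have at least $k$ neighbors outside $B$.
\end{enumerate}
Together they imply that $\Omega$ recovers every configuration in general position. Indeed, $\|Z\|_\Omega\le n\eps_0\le\eps_1$, so (R) and Lemma~\ref{lem:inertia} give a $1$-accurate set with complement of size at most $n/10$. Any $k$ of the $v_i$ span $\R^k$. Hence (X) and Lemma~\ref{lem:propagate}(a) turn a $t$-accurate set of this kind into a $(t+1)$-accurate set whose complement is at most half as large. This proves \eqref{eq:goal}.

Apply Theorem~\ref{thm:rip} with $\rho=k$, $\eta=0$ and $b=n/10$, noting that its hypothesis implies $K/(pb)\le1$. By \eqref{eq:loglog}, there is an absolute constant $C_1$ such that $G(n,p)$ satisfies (R) with probability at least $1-2e^{-n/10}$ whenever $np\ge C_1k\log k$. Property (R) is preserved by adding edges.

\begin{proof}[Proof of (b)]
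Fix $B$ with $|B|\le n/10$. Its vertices have independent neighborhoods outside $B$. For large $C$, Chernoff's bound shows that each has fewer than $k$ such neighbors with probability at most $q=e^{-np/10}$. Thus (X) fails with probability at most $\sum_{s\ge1}(2n\sqrt q)^s\le1/(2n)$. Since $p\le1$ forces $n\ge C\log n$, we also have $2e^{-n/10}\le1/(2n)$.
\end{proof}

\begin{proof}[Proof of (a)]
Generate the order by giving the pairs independent uniform labels in $[0,1]$. Let $G_-$ and $G_+$ consist of the pairs with labels at most $p_-=0.9\log n/n$ and $p_+=2\log n/n$, respectively.

The hypothesis gives $k=o(\log n)$. A binomial variable with mean $\mu\ge k$ is smaller than $k$ with probability at most $e^{-\mu}(e\mu/k)^k$. Hence $G_+$ has minimum degree at least $k$ with high probability. Also, $G_-$ has an isolated vertex with high probability \cite{JLR}. So with high probability
\[
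G_-\subseteq\Omega_{m_*}\subseteq G_+ .
\]
If $c\le0.9/C_1$, then $G_-$ satisfies (R) with high probability, and so does $\Omega_{m_*}$.

Call a set $B$ of size $s\in[2,n/10]$ \emph{bad} if $G_+[B]$ is connected and more than $s/2$ of its vertices have fewer than $k$ neighbors outside $B$ in $G_-$. For large $n$, each vertex has the latter property with probability at most $q=n^{-0.8}$, since the mean is at least $0.81\log n$. These events are independent of one another and of $G_+[B]$. Counting spanning trees, the expected number of bad sets of size $s$ is at most
\[
\binom ns s^{s-2}p_+^{s-1}\,2^sq^{(s+1)/2}
\le p_+^{-1}\sqrt q\,(2enp_+\sqrt q)^s
\le n^{0.6}\big(4en^{-0.4}\log n\big)^s .
\]
The sum over $s\ge2$ tends to zero, so with high probability there is no bad set.

Now let $|B|\le n/10$, and consider the components of $\Omega_{m_*}[B]$. The neighbors of a vertex outside its component lie outside $B$. A singleton component has at least $k$ such neighbors, by the definition of $m_*$. Any other component is connected in $G_+$ and is not bad, so at least half of its vertices have $k$ such neighbors. This proves (X).

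For $m<m_*$, some vertex $i$ has at most $r$ neighbors. General position gives $v_i\notin V(N(i))$ and $h=n-r\ge2$. Lemma~\ref{lem:reflect} applies.
\end{proof}

\begin{proof}[Proof of (c)]
Take $c\le1/4$. If $np\le\frac12\log n$, then with high probability there is an isolated vertex, and Lemma~\ref{lem:reflect} applies. Otherwise $np\to\infty$ and $np\le k\log k$. For $np\to\infty$ and $p\le1/2$, the chromatic number of $G(n,p)$ is with high probability
\[
(1+o(1))\frac{n\log(1/(1-p))}{2\log(np)};
\]
see \cite{Bollobas,Luczak,JLR}. For large $n$, this is at most $np/\log(np)\le k$.

Fix a proper $k$-coloring, and place the color classes at the vertices of a regular simplex in $\R^r$ with unit edges. Perturb the points into general position, keeping $|D_\alpha-1|<1/n$ for $\alpha\in\Omega$. Let $\hat D$ be the hollow symmetric matrix equal to $D$ on $\Omega$ and to $1$ on all other pairs. Then $\hat D=\one\one^\top-I+H$, where $H$ has operator norm less than $1$. Thus $-J\hat DJ=J(I-H)J$ is positive semidefinite of rank $n-1>r$. So $\hat D$ solves \eqref{eq:sdp} and differs from $D$.
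\end{proof}

\section{Arbitrary Configurations (Proof of Theorem~\ref{thm:instance})}\label{app:instance}

We say that a subspace $F$ \emph{misses} an index $i$ if $v_i\notin F$.

\subsection{Supporting Sampling Results}

\begin{lem}\label{lem:span}
Let $g,s>0$ with $ps\ge4(1+\log k)$. Suppose every subspace of codimension $d\ge1$ in $V(A)$ misses at least $\lambda_d=\max\{g,ds\}$ elements of $A$. Then a $p$-random subset $Q\subseteq A$ satisfies $V(Q)=V(A)$ with probability at least $1-e^{-pg/4}$.
\end{lem}
\begin{proof}
Give the elements of $A$ independent exponential arrival times of rate $1$. Each arrives by time $p$ with probability at most $p$. When the span of the arrivals has codimension $d$, it grows at rate at least $\lambda_d$. The time $T$ needed to span $V(A)$ is therefore stochastically dominated by a sum of independent exponentials with rates $\lambda_1,\dots,\lambda_k$. Since $(1-x)^{-1}\le e^{2x}$ for $0\le x\le1/2$,
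\[
\mathbb Ee^{gT/2}\le\prod_{d=1}^k\Big(1-\frac g{2\lambda_d}\Big)^{-1}
\le\exp\Big(\frac{g(1+\log k)}s\Big)\le e^{pg/4}.
\]
Markov's inequality gives $\mathbb P(T>p)\le e^{-pg/4}$.
\end{proof}

\begin{lem}\label{lem:nested}
Let $I_1,\dots,I_a$ be disjoint sets with $V(I_1)\supseteq\dots\supseteq V(I_a)$. A $p$-random subset $Q$ of their union satisfies $V(Q)\supseteq V(I_a)$ with probability at least $1-ke^{-pa}$.
\end{lem}
\begin{proof}
Let $F_j=V(Q\cap(I_1\cup\dots\cup I_j))$ and $d_j=\dim(V(I_j)+F_j)-\dim F_j$, with $F_0=\{0\}$ and $d_0=k$. Given the first $j-1$ layers, $V(I_j)$ has some dimension $d\le d_{j-1}$ modulo $F_{j-1}$. Choose $d$ elements of $I_j$ that are independent modulo $F_{j-1}$. Then $d_j$ is at most the number of these elements not in $Q$. Hence $\mathbb Ed_j\le(1-p)\mathbb Ed_{j-1}$, and $\mathbb P(d_a\ge1)\le ke^{-pa}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:instance}(a)}
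Since $p\le1$ and $h\ge\sigma$, the hypothesis gives
\begin{equation}\label{eq:hyp}
h\ge\sigma\ge p\sigma\ge C\log k,\qquad ph\ge C\log(kh).
\end{equation}
The numerical estimates below follow from \eqref{eq:hyp} when $C$ is large.

\emph{Step 1: a small core.} Partition $[n]$ into layers $I_1,I_2,\dots$, where each layer indexes a maximal linearly independent family among the remaining vectors. Their spans are nested, and the layers are eventually empty. Let $S=I_1\cup\dots\cup I_{kh}$, so that $|S|\le k^2h$. If a subspace misses an index outside $S$, it misses an index in each of the first $kh$ layers. Otherwise $S$ contains all the indices that it misses. In both cases,
\begin{equation}\label{eq:core}
\text{a subspace of codimension $d\ge1$ in $\R^k$ misses at least $\max\{h,d\sigma\}$ elements of $S$.}
\end{equation}

For $B\subseteq S$, put $d(B)=k-\dim V(S\setminus B)$. By \eqref{eq:core}, $d(B)\le|B|/\sigma$. Call $B$ \emph{stable} if every subspace of codimension $d\ge1$ in $V(S\setminus B)$ misses at least $d\sigma/2$ elements of $S\setminus B$.

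Every $B_0\subseteq S$ lies in a stable set $B$ with $|B|\le2|B_0|$. To see this, minimize $\phi(B)=|B|-\sigma d(B)/2$ over $B_0\subseteq B\subseteq S$. Then $|B|/2\le\phi(B)\le|B_0|$. If a subspace violated stability, adding the indices that it misses to $B$ would decrease $\phi$.

\emph{Step 2: three events.} We claim that each of the following fails with probability at most $1/(4h)$.
\begin{enumerate}
\item[(E1)] For each $\rho\in[k]$, the graph $\Omega[S]$ satisfies the hypothesis and conclusion of Theorem~\ref{thm:rip} with $b=\rho\sigma/8$.
\item[(E2)] For every stable $B$, with $A=S\setminus B$, at most $|B|/8$ vertices $i\in B$ have $V(N(i)\cap A)\ne V(A)$.
\item[(E3)] For every $a>kh$ and $i\in I_a$, the vector $v_i$ is spanned by the neighbors of $i$ in the first $\lceil a/2\rceil$ layers.
\end{enumerate}

For (E1), we have $p|S|\le k^3p\sigma$ and $p\sigma/8\ge K\log(e+k^3p\sigma)$. So Theorem~\ref{thm:rip} applies, and the failure probability is at most $2ke^{-\sigma/8}\le1/(4k\sigma)\le1/(4h)$.

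For (E2), fix a stable $B$ of size $m\ge1$. Stability does not depend on $\Omega$, and the sets $N(i)\cap A$ for $i\in B$ are independent. If each fails to span with probability at most $q$, then $B$ violates (E2) with probability at most $2^mq^{m/8}$. There are two cases.
\begin{itemize}
\item If $m\ge h/2$, Lemma~\ref{lem:span} with $g=s=\sigma/2$ gives $q=e^{-p\sigma/8}$. There are at most $(2ek^2)^m$ choices of $B$. Their total contribution is at most $(4ek^2e^{-p\sigma/64})^m\le e^{-m}$.
\item If $m<h/2$, then by \eqref{eq:core} every proper subspace of $\R^k$ misses at least $h/2$ elements of $A$. Lemma~\ref{lem:span} with $g=h/2$ and $s=\sigma/2$ gives $q=e^{-ph/8}$. The total contribution is at most $(2k^2he^{-ph/64})^m\le h^{-2m}$.
\end{itemize}
The sum over $m$ is at most $2e^{-h/2}+2h^{-2}\le1/(4h)$.

For (E3), Lemma~\ref{lem:nested} bounds the failure probability by
\[
\sum_{a>kh}k^2e^{-pa/2}\le\frac{2k^2}{p}e^{-pkh/2}\le2k^2he^{-ph}\le\frac1{4h}.
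\]
From now on we assume all three events and prove \eqref{eq:goal}.

\emph{Step 3: recovering the core.} Suppose $S\setminus B_0$ is $t$-accurate. This holds initially with $t=0$ and $B_0=S$. Choose a stable $B\supseteq B_0$ with $|B|\le2|B_0|$. Let $B_1$ be the set of its exceptional vertices in (E2). Put
\[
A=S\setminus B,\qquad A'=B\setminus B_1,\qquad \rho=d(B)\le|B|/\sigma .
\]
Apply Lemma~\ref{lem:propagate}(b) with $\eps=\eps_t$. It bounds the entries on $A'\times A$ by $\eps'\le\eps_{t+1}$. It also shows that $Z_{A'A'}$ has at most $\rho$ eigenvalues smaller than $-\eta$, where $\eta=8n\Lambda^3\sqrt{\Delta\eps_t}$.

If $\rho=0$, then $Z_{A'A'}+\eta I\succeq0$. All entries of the hollow matrix $Z_{A'A'}$ are then at most $\eta$ in absolute value, and we put $B_2=\emptyset$. If $\rho\ge1$, pad $Z_{A'A'}$ with zeros to an $S\times S$ matrix and apply (E1), recalling that $K/(pb)\le1$. This gives an exceptional set $B_2$ with $|B_2|<\rho\sigma/8\le|B|/8$. In either case,
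\[
|Z_{ij}|\le n\eps_t+n\eta\le M\sqrt{\eps_t}=\eps_{t+1}\qquad(i,j\in A'\setminus B_2).
\]
Thus $S\setminus(B_1\cup B_2)$ is $(t+1)$-accurate, and $|B_1\cup B_2|\le|B|/4\le|B_0|/2$. After at most $1+\log_2n$ rounds, the exceptional set is empty.

\emph{Step 4: the remaining points.} Suppose the union of the first $a\ge kh$ layers is $t$-accurate. By (E3) and Lemma~\ref{lem:propagate}(a), the union of the first $2a$ layers is $(t+1)$-accurate. At most $\log_2n$ further rounds cover $[n]$. The total is at most $1+2\log_2n\le3\log_2n$, which proves \eqref{eq:goal}. \qed

\subsection{Proof of Theorem~\ref{thm:instance}(b)}
Either $p\le2c/\sigma$ or $p\le2c\log h/h$.

In the first case, let $F$ attain the minimum defining $\sigma$. Let $d$ be its codimension, and let $T$ be the set of the $d\sigma$ indices that it misses. For a $p$-random subset $Q\subseteq[n]$, the space $F+V(Q)$ has codimension at least $d-|Q\cap T|$. It therefore misses at least $\sigma(d-|Q\cap T|)$ indices, all of them in $T$. So at most $\sigma|Q\cap T|$ indices $i\in T$ satisfy $v_i\in V(Q)$. Taking expectations, some $i\in T$ has $\mathbb P(v_i\in V(Q))\le p\sigma$. The neighborhood $N(i)$ is distributed as $Q\setminus\{i\}$. By Lemma~\ref{lem:reflect}, $\Omega$ determines $P$ with probability at most $p\sigma\le2c$, which suffices for $c\le1/20$.

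In the second case, take a hyperplane that misses exactly $h$ points. The graph induced on those points is distributed as $G(h,p)$. If it has an isolated vertex, Lemma~\ref{lem:reflect} applies. For $p\le\log h/(2h)$, an isolated vertex exists with probability at least $9/10$ once $h$ exceeds an absolute constant $h_0$ \cite{JLR}. For $2\le h\le h_0$, the graph has no edges with probability at least $9/10$ when $c$ is small enough. \qed

\end{document}
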